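\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}

\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\even}{even}
\newcommand{\eqd}{\overset{\rm d}=}
\newcommand{\inp}{\overset{\rm p}\to}

\begin{document}

\title{Mean field TSP with repeated visits and the longest cycle of a sparse random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The limit length 2.0415 of the mean field traveling salesman tour refers to a salesman who never enters a city twice. Without this restriction the problem becomes the TSP in the random shortest path metric.

We prove that the length of the shortest closed walk through all vertices converges, and that the limit is given by a replica symmetric cavity equation with two fields. If vertices may be repeated but edges may not, we solve the corresponding equation and obtain the limit $1.993\ldots$ The same method shows that for every $c>1$, the length of the longest cycle in $G(n,c/n)$, divided by $n$, converges to a constant given by the cavity method.
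\end{abstract}

\section{Introduction}

In \cite{PW}, Parisi and W\"astlund solved the cavity equation for the mean field traveling salesman problem (TSP) and turned the solution into a second proof of the limit theorem of \cite{W10}. Their tours are Hamilton cycles. They remark that the salesman can do better if he may repeat vertices, or both vertices and edges, and they leave these two versions aside. Here we determine the limit for both. The method also gives the asymptotic length of the longest cycle of a sparse random graph in the whole supercritical phase.

Let the edges of $K_n$ have independent lengths, uniform on $[0,1]$. We write $L_n^W$ for the length of the shortest closed walk that visits every vertex. This is the ordinary TSP in the shortest path metric of the graph, a standard non-Euclidean model of a random metric space \cite{KS, BEMR}. We write $L_n^T$ for the length of the shortest such walk that is a \emph{trail}, meaning that no edge is traversed twice.

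The analysis of Hamilton cycles rests on Frieze's theorem \cite{F04} that connectivity can be ignored, so that only the degree conditions remain. For walks this reduction breaks down. An edge traversed back and forth satisfies the degree conditions at both endpoints, although it may form a component on its own. The shortest walk can make excursions along trees of any size, and each of these trees has to be attached to the rest.

Our third problem has no edge lengths. We let $C_n(c)$ be the length of the longest cycle in the Erd\H{o}s-R\'enyi graph $G(n,c/n)$.

\subsection{The cavity predictions}

Let $w_1,w_2,\dots$ be the points of a rate 1 Poisson process on $(0,\infty)$. For Hamilton cycles, the equation of \cite{MP, KM} says that a random variable $p$ is distributed as the second smallest of the numbers $w_i-p_i$, where the $p_i$ are independent copies of $p$. We now state the equations for our three problems. They are derived in Section~\ref{S:cavity}.

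For a sequence $x=(x_i)$, let $\odd(x)$, $\even(x)$ and $\even^+(x)$ be the minimum of $\sum_{i\in S}x_i$ over finite sets $S$ that are respectively of odd size, of even size, and nonempty of even size. The equation for trails is
\begin{equation}\label{trail}
p\eqd \even^+(x)-\odd(x),\qquad x_i=w_i-p_i.
\end{equation}

For walks the unknown is the law of a pair $(p,b)$ with $b\geq0$. Given independent copies $(p_i,b_i)$, put
\begin{equation}\label{offers}
x_i=w_i-p_i+(b_i-2w_i)^+,\qquad y_i=\max(2w_i,b_i).
\end{equation}
The equation is $(p,b)\eqd(Z_0-Z_1,\,Z_0-Z_2)$, where
\begin{equation}\label{walk}
Z_0=\min\Big(\even^+(x),\ \min_i y_i\Big),\quad Z_1=\odd(x),\quad Z_2=\even(x).
\end{equation}
Solutions of \eqref{trail} and \eqref{walk} are required to have finite second moments. A prime will denote an independent copy.

For the longest cycle there is a parameter $\lambda>0$. Take a Poisson($c$) number of independent copies $p_i$ of $p$, and let $m_1\geq m_2$ be the two largest among the numbers $1+p_i$, $-\lambda$ and $-\infty$. The equation is
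\begin{equation}\label{cycle}
p\eqd\min(m_1,-m_2),
\end{equation}
and the value attached to a solution is
\begin{equation}\label{bethe}
B=E(m_1+m_2)^+-\frac c2\,E(1+p+p')^+.
\end{equation}
A cavity treatment of cycles in sparse graphs was given in \cite{MS}.

\subsection{Rigorous results}

The length of the shortest Hamilton cycle converges to $L^\star_{TSP}\approx2.0415$ \cite{F04, W10, PW}, and the cavity method is known to be correct for that problem also in higher pseudo-dimension \cite{W12}. The order of magnitude of $L_n^W$ and the performance of heuristics were studied in \cite{BEMR}. To our knowledge, neither $L_n^W$ nor $L_n^T$ was known to converge.

\begin{Thm}\label{T:walk}
Equation \eqref{walk} has a solution. For every solution,
\begin{equation}\label{Wlimit}
L_n^W\inp\frac12\int_0^\infty E\max\big(0,\ p+p'-w,\ b-2w,\ b'-2w\big)\,dw.
\end{equation}
\end{Thm}

We have not found a closed form for \eqref{Wlimit}, and we do not prove that the solution is unique, only that all solutions give the same value. For trails we can say more.

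\begin{Thm}\label{T:trail}
Let $g$ be the positive root of $ge^g=2+\sinh g$. For $u\geq g$ let $v(u)$ be the root in $(0,g]$ of
\begin{equation}\label{curve}
ve^u=2+u+\sinh v-v.
\end{equation}
Then
\begin{equation}\label{Tlimit}
L_n^T\inp\frac{g^2}2+\int_g^\infty v(u)\,du.
\end{equation}
\end{Thm}

Numerically $g\approx1.1067$, and the limit is approximately $1.993$.

That $C_n(c)$ is of order $n$ for $c>1$ goes back to \cite{AKS}. Anastos and Frieze \cite{AF} proved that $C_n(c)/n$ converges when $c$ is large. Their result was extended to $c\geq20$ in \cite{An}, and the fluctuations in that range are treated in \cite{AEKP}. We know of no earlier limit theorem for smaller $c$.

\begin{Thm}\label{T:cycle}
Let $V(c,\lambda)$ be the minimum of \eqref{bethe} over the solutions of \eqref{cycle}. For every $c>1$,
$$\frac{C_n(c)}n\inp f(c):=\lim_{\lambda\to\infty}V(c,\lambda).$$
\end{Thm}

Several of our tools are borrowed. The first integral in Section~\ref{S:trail} follows \cite{PW}. Building a solution on an infinite tree from the cavity equation, and comparing it with competitors along alternating paths, is the method of Aldous \cite{A01}. For matchings, the use of short augmenting paths to show that the optimum is determined locally appears in \cite{NO, EL}, a minimum over fixed points appears in \cite{BLS}, and general weighted trees are treated in \cite{ELMP, KL}. Pairing the changes at a vertex is classical in the theory of general factors \cite{Co, Mu}.

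There are two new points. The first is a way of accounting for doubled edges that expresses connectivity locally and still permits alternating paths (Sections~\ref{S:diluted} and~\ref{S:exchange}). The second is a bound on the sensitivity of the longest cycle to the edge density (Proposition~\ref{P:sensitivity}), which is what allows us to treat every $c>1$.

\section{Solving the equation for trails}\label{S:trail}

\begin{Prop}\label{P:ode}
Equation \eqref{trail} has a unique solution. For this solution, $\frac14E\big[((p+p')^+)^2\big]$ equals the right hand side of \eqref{Tlimit}.
\end{Prop}

\begin{proof}
Let $p$ be a solution and put $G(s)=E(s+p)^+$. The $x_i$ form a Poisson process with on average $G(s)$ points below $s$.

Let $N$ be the number of negative points. If $N\leq1$, then $\even^+(x)-\odd(x)$ is the second smallest point. If $N\geq2$, it equals $\min|x_i|$ for odd $N$ and $-\min|x_i|$ for even $N$. For $t\geq0$ write $u=G(t)$ and $v=G(-t)$. We obtain
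\begin{equation}\label{tails}
P(p>t)=e^{-u}(1+u+\sinh v-v),\quad P(p<-t)=e^{-u}(\cosh v-1).
\end{equation}
Since $G'(s)=P(p>-s)$, it follows that
\begin{equation}\label{system}
\frac{du}{dt}=1-e^{-u}(\cosh v-1),\qquad \frac{dv}{dt}=-e^{-u}(1+u+\sinh v-v).
\end{equation}
The right hand sides are $\partial H/\partial v$ and $-\partial H/\partial u$, where
$$H(u,v)=v-e^{-u}(2+u+\sinh v-v).$$
Hence $H$ is constant. As $t\to\infty$ we have $u\to\infty$ and $v\to0$, so the constant is zero, which is \eqref{curve}. At $t=0$ we have $u=v$, and therefore $u=v=g$. This determines the solution of \eqref{system}.

Conversely, solve \eqref{system} from $(g,g)$. In the region $0\leq v\leq g\leq u$, the derivative $du/dt=\partial H/\partial v$ is bounded below by a positive constant, and $v$ decreases. Since $H=0$, the function $v$ stays positive and tends to zero exponentially fast. We obtain an increasing function $G$ on the real line. For a Poisson process with this mean function, $p=\even^+(x)-\odd(x)$ has the tails \eqref{tails}. Then \eqref{system} gives $E(s+p)^+=G(s)$, so $p$ is a solution.

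Finally,
$$\frac14E\big[((p+p')^+)^2\big]=\frac12\int_{-\infty}^\infty G(s)G'(-s)\,ds.$$
The negative half-line contributes $\int_g^\infty v\,du$ to the integral. By partial integration, the positive half-line contributes $g^2+\int_g^\infty v\,du$.
\end{proof}

\section{From the cavity equations to the finite graph}

\subsection{Units and the diluted problems}\label{S:diluted}

From now on the edge lengths of $K_n$ are multiplied by $n$. We think of the edges as supplying \emph{units} to the vertices. An edge of length $w$ is in one of the following states.
\begin{itemize}
\item It is \emph{unused}, and supplies and costs nothing.
\item It is \emph{single}, supplies one unit to each endpoint, and costs $w$.
\item It is \emph{doubled} and \emph{serves} one of its endpoints. It supplies two units to that endpoint and none to the other, and costs $2w$.
\end{itemize}
A vertex may also buy units, at price $\lambda$ each. A \emph{configuration} is a choice of states and purchases such that the total number of units at each vertex lies in a given set $D$. We allow $\lambda=\infty$, which means that nothing can be bought.

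In the \emph{diluted walk problem}, $D=\{2,4,6,\dots\}$. The \emph{diluted trail problem} has the same $D$ but no doubled edges. The \emph{diluted cycle problem} is posed on $G(n,c/n)$, with $D=\{0,2\}$ and no doubled edges. There an edge has cost $w=-\rho$, where the \emph{reward} $\rho$ is 1. Occasionally we let the rewards be bounded i.i.d.\ variables with $\rho\leq2$.

Let $M_n(\lambda)$ be the minimum cost of a configuration. An edge of length more than $2\lambda$ is never used in an optimum, since it is cheaper to buy its two units.

The point of the definition is that every used edge supplies exactly two units. In the walk problem, a component where nothing is bought therefore has at least as many edges as vertices. It contains a cycle, and short cycles are rare.

\begin{Prop}\label{P:completion}
Consider walks or trails, and let $L_n$ be $L_n^W$ or $L_n^T$ accordingly. If $M_n(\lambda)/n\inp\ell(\lambda)$ for every finite $\lambda$, then $\ell(\lambda)\leq L^\star_{TSP}$ and $L_n\inp\lim_{\lambda\to\infty}\ell(\lambda)$.
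\end{Prop}

\begin{proof}
A closed trail through all vertices is a configuration. Given a closed walk through all vertices, reduce the multiplicity of each of its edges to 1 or 2, preserving parity, and choose a rooted spanning tree among these edges. Let each doubled edge of the tree serve its endpoint farther from the root, and let the other doubled edges serve either endpoint. Every vertex receives an even number of units, and this number is positive except possibly at the root. Thus $M_n(\lambda)\leq nL_n+2\lambda$. This gives the lower bound on $L_n$, and also $\ell(\lambda)\leq L^\star_{TSP}$.

For the upper bound we first note that any $m$ given vertices can be joined by a tree, consisting of edges of shortest paths, whose expected length is at most
\begin{equation}\label{steiner}
m\big(\log(n/m)+3\big).
\end{equation}
Indeed, we may replace the lengths by exponential variables of mean $n$, which are stochastically larger. In the growth of the ball around a vertex, step $i$ then takes mean time $1/i+1/(n-i)$, and the vertices are reached in a uniformly random order independent of these times. Let $I$ be the step at which one of $j$ given vertices is first reached. Then $E(I)\leq n/j$ and $P(I\geq i)\leq(n-i)/(n-1)$. The expected distance to the $j$ vertices is therefore at most $\log(n/j)+2$. Joining each of the $m$ vertices to the preceding ones gives \eqref{steiner}.

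Fix a small $\epsilon>0$ and take three independent systems of lengths $w^0,w^1,w^2$. We can couple them with the true lengths $w$ so that on every edge
$$w\leq\min\Big(\frac{w^0}{1-2\epsilon},\ \frac{w^1}\epsilon,\ \frac{w^2}\epsilon\Big).$$
Let $X$ be an optimal configuration for $w^0$. Let $A$ consist of the vertices that buy, together with one vertex from each component of $X$ where nothing is bought. Each such component contains a cycle of edges of length at most $2\lambda$. The expected number of such cycles with fewer than $r$ edges is bounded for each $r$, so there are $o(n)$ such components. Hence $|A|\leq3n/\lambda$ with high probability.

Join $A$ by a tree $T_1$ as in \eqref{steiner}, using the lengths $w^1$. Its expected length is at most $\delta n$, where $\delta=O(\log\lambda/\lambda)$. Counting separately the edges shorter and longer than $\sqrt\delta$, we see that $T_1$ has $O(\sqrt\delta\,n)$ vertices in expectation. Join these vertices by a tree $T_2$, using $w^2$. Its expected length is $O(\sqrt\delta\log(1/\delta)\,n)$.

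All vertices of odd degree in the multigraph $X+T_1$ lie in $T_2$. Hence there is a subforest $F$ of $T_2$ such that $X+T_1+F$ has only even degrees. This multigraph is connected and spanning, so it is the edge set of a closed walk. Letting $\lambda\to\infty$ and then $\epsilon\to0$ proves the upper bound for walks.

For trails we must also remove repetitions between $X$, $T_1$ and $F$. With high probability all distances in each system are $O(\log n)$ \cite{J}, so the edges we have used are shorter than $\log^2n$ in their respective systems. With high probability there are at most $\log^5n$ edges that are this short in two systems, and all degrees in $X+T_1+F$ are $O(\log^2n)$. Moreover, any two vertices are joined by at least $n^{1/3}/2$ two-edge paths with both lengths at most $n^{2/3}$. We can therefore replace each extra copy of an edge by such a path of unused edges, at total cost $o(n)$.
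\end{proof}

\subsection{Invariant configurations on the tree}

The local limit of $K_n$ with the rescaled lengths is the Poisson weighted infinite tree (PWIT). In this tree the edges from each vertex to its children have lengths given by a rate 1 Poisson process. The local limit of $G(n,c/n)$ is the Poisson($c$) Galton-Watson tree. We refer to \cite{AS, AL} for these facts and for those in the next paragraph.

A random marking of either tree, with root $o$, is \emph{invariant} if it satisfies the mass transport principle
$$E\sum_vh(o,v)=E\sum_vh(v,o)$$
for every nonnegative function $h$ of the marked tree and two vertices that does not depend on the choice of root. Local limits of marked finite graphs are invariant. Invariance is preserved under local limits, and under adding marks by a possibly randomized rule that ignores the root. Two invariant markings can be coupled invariantly by taking them conditionally independent given the tree. No such rule can, with positive probability, single out finitely many members of an infinite class of vertices or edges.

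The cost $\kappa(X)$ of an invariant configuration $X$ is the expected cost of the purchases at $o$ plus half the expected cost of the edges at $o$. We define $\ell(\lambda)$ to be the infimum of $\kappa(X)$. Proposition~\ref{P:limit} will show that this agrees with the earlier notation.

\subsection{The cavity configuration}\label{S:cavity}

Consider an edge $uv$ of a finite tree. Let $Z_j$ be the least cost on the side of $u$, given that the edge supplies $j$ units to $u$. We call $(p,b)=(Z_0-Z_1,\,Z_0-Z_2)$ the \emph{message} from $u$ to $v$.

Suppose that another edge at $u$ has length $w_i$ and brings the message $(p_i,b_i)$. Up to a constant, the least cost of this edge and everything behind it is $\min(0,2w_i-b_i)$, $w_i-p_i$ or $2w_i$, according as it supplies 0, 1 or 2 units to $u$. The extra costs of one unit and of two units are thus the numbers $x_i$ and $y_i$ of \eqref{offers}. Since $y_i\geq0$, it only pays to be served by a doubled edge when $u$ receives nothing else. This gives \eqref{walk}, up to a constant common to $Z_0$, $Z_1$ and $Z_2$.

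For finite $\lambda$, the purchases add one more index to \eqref{walk}, with $x=\lambda$ and $y=2\lambda$. We call the result the \emph{finite-$\lambda$ equation}. Without doubled edges only $p$ is needed. The same computation then gives \eqref{trail} for trails with $\lambda=\infty$. For cycles it gives \eqref{cycle}, with $1+p_i$ replaced by $\rho_i+p_i$ if the rewards are random.

Given a solution of one of these equations, we can put messages on all directed edges of the infinite tree, as in \cite{A01, AS}. We place independent messages pointing towards the root at depth $k$, propagate them, let $k\to\infty$, and then compute the messages pointing away from the root. The resulting marking is invariant and satisfies the recursion everywhere. The two messages on an edge have the given law, and they are independent of each other and of the length of the edge.

For a finite subtree $S$, the \emph{problem on $S$} is to minimize the cost of the purchases in $S$ and of all edges meeting $S$. An edge leaving $S$ is charged in addition $0$, $-p$ or $-b$, according as it supplies 0, 1 or 2 units to its outer endpoint, where $(p,b)$ is the message coming from that endpoint. By the recursion, if we prescribe the state of one edge, with length $w$ and messages $(p,b)$ and $(p',b')$, then the least cost in this problem is a constant plus
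\begin{equation}\label{states}
0,\qquad w-p-p',\qquad 2w-b,\qquad 2w-b'
\end{equation}
for the four states respectively. Without doubled edges only the first two occur.

\begin{Prop}\label{P:cavity}
Assume in the cycle problem that the rewards have a continuous law. Almost surely, every edge has a unique state minimizing \eqref{states}. These states, with the necessary purchases, form an invariant configuration $X^\star$ that solves the problem on every finite subtree.
\end{Prop}

\begin{proof}
Every solution of the problem on $S$ puts each edge in a minimizing state, so it is enough to prove uniqueness. Since $w$ has a continuous law and is independent of the messages, the only possible tie is between the two doubled states. Call an edge \emph{undecided} if both of them attain the minimum. For such an edge, $b=b'>2w$.

Let $e=uv$ be undecided. The problem on $\{u\}$ has one solution where $e$ serves $u$ and one where $e$ serves $v$, and they have the same single and the same doubled edges. In the first, $u$ receives no other units, since otherwise $e$ could be dropped. So $u$ has no single edge. In the second, $u$ does not buy two units, since it would be cheaper to make $e$ single and buy one unit at each endpoint. Hence in the second solution $u$ is served by another doubled edge, which in the first serves its other endpoint. That edge is also undecided. Thus the graph of undecided edges has no leaves.

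Put $a=b-p=Z_1-Z_2$ for every message. The message from $u$ along $e$ has $b>0$, which forces $\even(x)=0$. If $i$ is any other undecided edge at $u$, then
$$a=\odd(x)\leq x_i=a_i-w_i<a_i.$$
So along a non-backtracking path of undecided edges, the value of $a$ in the message coming from ahead increases strictly.

The expected number of undecided edges at the root is at most $E(b)/2<\infty$. If it were positive, then by mass transport the non-backtracking random walk started from a typical directed undecided edge would be stationary. A stationary sequence cannot be strictly increasing.
\end{proof}

\subsection{An exchange argument}\label{S:exchange}

For finite $\lambda$, we call a configuration \emph{locally optimal} if no finite change lowers its cost. By Proposition~\ref{P:cavity}, $X^\star$ is locally optimal. On a nonamenable tree, local optimality does not in general imply optimality. In our problems it does, because the difference of two configurations splits into one-dimensional pieces.

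\begin{Thm}\label{T:exchange}
Let $X$ be an invariant configuration of finite cost. Suppose either that $\lambda<\infty$ and $X$ is locally optimal, or that $\lambda=\infty$ and $X$ is the configuration $X^\star$ of a solution of \eqref{trail} or \eqref{walk}. Then $\kappa(X)=\ell(\lambda)$.
\end{Thm}

\begin{proof}
Let $X'$ be an invariant configuration of finite cost, coupled invariantly with $X$ and with the messages if there are any. We show that $\kappa(X')\geq\kappa(X)$.

We describe the change from $X$ to $X'$ by \emph{moves}. A move has one or two \emph{ends}, and an end is a change by $+1$ or $-1$ of the total at a vertex.
\begin{itemize}
\item Each unit by which a purchase changes is a move with one end.
\item A doubled edge that changes the endpoint it serves gives two equal moves, each transferring one unit between the endpoints. Either move alone makes the edge single.
\item Any other change of state of an edge is one move with two ends. For instance, doubling an unused edge so that it serves $u$ has two positive ends at $u$.
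\end{itemize}
Suppose that the moves are divided into groups, and that each group is applied to $X$ on its own. On each edge and each purchase, the resulting changes of cost add up to at most the change from $X$ to $X'$. There is equality except when the two moves of a reversed edge are separated, and then the inequality reads $-w-w\leq0$.

At each vertex, pair positive ends with negative ends as far as possible. The remaining ends have the same sign and are even in number, and we pair them among themselves. All choices are made uniformly at random. Since $D$ is a set of consecutive even numbers, the total at the vertex stays in $D$ if we apply any subset of the pairs. The pairs link the moves into paths and cycles, which we call \emph{chains}. The expected number of pairs at the root is finite, since $X$ and $X'$ have finite cost.

Let $\sigma$ be a finite set of consecutive moves of a chain, and let $\Delta(\sigma)$ be the change of cost when $\sigma$ is applied to $X$. At most two ends of $\sigma$ have their partner outside $\sigma$, and we call them \emph{loose}. We claim that there are finite numbers $K(v)\geq0$, defined without reference to the root, such that
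\begin{equation}\label{stable}
\Delta(\sigma)+\sum_{\text{loose ends}}K(v)\geq0,
\end{equation}
where $v$ is the vertex of the loose end.

For finite $\lambda$ we take $K(v)=\lambda+2$. For walks and trails, a loose end is repaired by buying one unit. For cycles, it is repaired either by buying a unit or by discarding one. If the discarded unit comes from an edge, we delete that edge and buy a unit at its other endpoint. The result is a configuration that differs from $X$ in finitely many places, so \eqref{stable} follows from local optimality.

For $\lambda=\infty$, take the two shortest edges at $v$ that are unused in both $X$ and $X'$, and let $K(v)$ be the sum of their values $|x_i|$. Let $S$ be the subtree spanned by $\sigma$. Its edges are used in $X$ or $X'$, so the two chosen edges lead out of $S$. In the problem on $S$, we can repair a loose end at $v$ by making one of them single, at cost at most $K(v)$. Now \eqref{stable} follows from Proposition~\ref{P:cavity}.

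Next we break each pair independently, with probability $\epsilon/(1+K(v))$ for a pair at $v$. This cuts the chains into \emph{segments}. An infinite chain contains a pair with $K\leq k$ for some $k$. It then extends indefinitely and contains infinitely many such pairs in both directions, since otherwise we could single out finitely many of its elements. Hence almost surely all segments are finite.

For a segment $\sigma$ and one of its vertices $v$, let $s(v,\sigma)$ be the share of $v$ in the left hand side of \eqref{stable}. This share consists of the change of its purchase cost, half the changes on its edges, and the terms for its loose ends. The sum $\sum_\sigma|s(o,\sigma)|$ is integrable. By mass transport, we may average the shares over the vertices of each segment without changing the expectation at the root. Therefore
$$0\leq E\sum_\sigma s(o,\sigma)\leq\kappa(X')-\kappa(X)+2\epsilon\,E(\text{number of pairs at }o).$$
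Now let $\epsilon\to0$.
\end{proof}

\begin{Prop}\label{P:limit}
In all three problems, $M_n(\lambda)/n\inp\ell(\lambda)$ for finite $\lambda$. For walks and trails, $L_n\inp\ell(\infty)$.
\end{Prop}

\begin{proof}
For finite $\lambda$ only the edges of a sparse random graph matter. Every subsequence has a further subsequence along which the optimal configurations converge locally. The limit is invariant, and its cost is the limit of $E(M_n(\lambda))/n$. It is locally optimal, since a finite improvement occurring with positive probability would also occur in the finite graph for large $n$. By Theorem~\ref{T:exchange} its cost is $\ell(\lambda)$.

Resampling one edge changes $M_n(\lambda)$ by a bounded amount, and changes it at all only with probability $O(1/n)$. By the Efron-Stein inequality the variance is $O(n)$. This proves the first statement.

In view of Proposition~\ref{P:completion}, it remains to show that $\ell(\lambda)\to\ell(\infty)$. Clearly $\ell(\lambda)$ is increasing and at most $\ell(\infty)$. In an optimal invariant configuration, the root buys with probability $O(1/\lambda)$. It uses an edge longer than $r$ with probability $O(1/r)$, uniformly in $\lambda$. A subsequential local limit as $\lambda\to\infty$ is therefore a configuration without purchases. By Fatou's lemma its cost is at most $\lim\ell(\lambda)$.
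\end{proof}

\section{The shortest closed walk}

\subsection{The limit as $\lambda\to\infty$}

\begin{Prop}\label{P:exists}
Equation \eqref{walk} has a solution, with exponential tails.
\end{Prop}

\begin{proof}
For finite $\lambda$, the possibility of buying units shows that the output of the recursion satisfies $|p|\leq\lambda$ and $0\leq b\leq2\lambda$. For inputs in this rectangle, only the edges of length at most $2\lambda$ matter. The recursion thus defines a weakly continuous map on the laws on the rectangle, and Schauder's theorem gives a solution of the finite-$\lambda$ equation. We show that these solutions have uniformly exponential tails as $\lambda\to\infty$.

The corresponding configuration $X^\star$ has cost $\ell(\lambda)\leq L^\star_{TSP}$. By \eqref{states}, an edge is used whenever $w<p+p'$ or $2w<b$. Hence $E\big[((p+p')^+)^2\big]$ and $E(b^2)$ are bounded.

We claim that the probability that the root has a single edge is bounded away from zero. Otherwise, along some sequence $\lambda\to\infty$, all but a vanishing fraction of the vertices are served by doubled edges, and distinct vertices by distinct edges. The shortest edge at a vertex has mean length 1. With probability $1/2$ it is also the shortest edge at its other endpoint. In that case one of the two endpoints must use another edge, and the shortest alternative is longer by $1/2$ on average. So the mean length of the serving edge is at least $9/8-o(1)$. The cost is then at least $9/4-o(1)$, which contradicts $L^\star_{TSP}<2.05$.

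A single edge has $w<p+p'$, so $E(p+p')^+$ is bounded away from zero. By the Cauchy-Schwarz inequality, so is $P(p+p'>0)$, and hence so is $P(p>0)$. It follows that there are constants $\alpha,\beta>0$, independent of large $\lambda$, such that $P(p>0,\ b\leq\beta)\geq\alpha$.

We have $x_i=w_i-p_i$ whenever $2w_i\geq b_i$. Hence the $x_i$ contain a Poisson process of rate $\alpha$ on $(\beta,\infty)$. Let $t_1<t_2$ be its first two points. By \eqref{walk},
$$0\leq Z_0-Z_2\leq t_1+t_2,\qquad |Z_1-Z_2|\leq t_1.$$
This gives the uniform exponential tails.

Finally we take a subsequential weak limit as $\lambda\to\infty$. By the tail bounds, the purchases and the edges longer than $r$ affect the recursion with a probability that is uniformly small for large $r$ and $\lambda$. The limit therefore solves \eqref{walk}.
\end{proof}

\subsection{The length of the tour}

\begin{proof}[Proof of Theorems \ref{T:walk} and \ref{T:trail}]
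Take any solution of \eqref{walk}, and put
$$\varphi(w)=\max(0,\ p+p'-w,\ b-2w,\ b'-2w).$$
By \eqref{states}, an edge of length $w$ has multiplicity $-\varphi'(w)$ in $X^\star$. Hence
$$\kappa(X^\star)=-\frac12E\int_0^\infty w\,\varphi'(w)\,dw=\frac12E\int_0^\infty\varphi(w)\,dw,$$
which is finite since the solution has second moments. By Theorem~\ref{T:exchange} this equals $\ell(\infty)$, and by Proposition~\ref{P:limit} it is the limit of $L_n^W$. Together with Proposition~\ref{P:exists}, this proves Theorem~\ref{T:walk}.

For trails the same argument applies with $\varphi(w)=(p+p'-w)^+$. The value is then given by Proposition~\ref{P:ode}.
\end{proof}

The diluted walk problem can be solved in polynomial time, since it is a weighted matching problem with prescribed degrees. Replace an edge $uv$ of length $w$ by two new vertices $s,t$ of degree 1, joined by an edge of cost 0. Give $su$ and $tv$ cost $w/2$, and give $sv$ and $tu$ cost $3w/2$. This reproduces the four states and their costs. Each original vertex gets degree $2n$ and $n-1$ free loops. Purchases are edges to one extra vertex with degree $2n$ and $n$ free loops. The proof of Proposition~\ref{P:completion} therefore yields, for each $\epsilon>0$, a randomized polynomial time algorithm whose walk is within a factor $1+\epsilon$ of the optimum with high probability.

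\section{The longest cycle}

In this section we speak of the \emph{gain} of a configuration, which is minus its cost. When the rewards are random, we replace $1+p_i$ by $\rho_i+p_i$ in \eqref{cycle} and \eqref{bethe}, and $1+p+p'$ by $\rho+p+p'$. The recursion acts continuously on the laws on $[-\lambda-2,\lambda]$, so it always has a solution.

\subsection{The finite-$\lambda$ formula}

\begin{Prop}\label{P:bethe}
Every solution satisfies $B\geq-\ell(\lambda)$, with equality if the rewards have a continuous law. For rewards equal to 1 we have $V(c,\lambda)=-\ell(\lambda)$.
\end{Prop}

\begin{proof}
Put the messages of a solution on the tree, and let $X$ be an invariant configuration, coupled invariantly with them. We may assume that no vertex buys two units. Each edge at the root offers its reward plus the incoming message, and a purchase offers $-\lambda$. Let $R$ be the sum of the offers that $X$ accepts at the root. For an edge $e$, let $\theta_e$ be its reward plus both its messages. By mass transport, the gain of $X$ is
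$$E\Big(R-\frac12\sum_{e\ni o,\ e\in X}\theta_e\Big).$$
Hence $B$ exceeds the gain by
\begin{equation}\label{slack}
E\Big(r-\frac12\sum_{e\ni o}r_e\Big),\quad\text{where }r=(m_1+m_2)^+-R,\quad r_e=\theta_e^+-\theta_e1_{e\in X}.
\end{equation}

Here $r$ is the loss of $X$ compared with a best choice of zero or two offers. By the recursion, $r_e$ is the least loss among the choices that agree with $X$ on $e$. Compare $X$ with a fixed best choice, and pair the offers on which they differ, as in the proof of Theorem~\ref{T:exchange}. Each pair can be exchanged on its own. The losses from these exchanges add up to $r$, and each of them is at least $r_e$ for every edge $e$ in the pair. On all other edges $r_e=0$. So \eqref{slack} is nonnegative, and $B\geq-\ell(\lambda)$.

For continuous rewards we may take $X=X^\star$. Then $r$ and all $r_e$ vanish, so equality holds.

Now let the rewards be uniform on $[1,1+\eta]$. This changes $\ell(\lambda)$ by at most $\eta$. A subsequential limit of solutions as $\eta\to0$ is a solution for rewards 1, and it has $B=-\ell(\lambda)$.
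\end{proof}

In particular $V(c,\lambda)$ lies in $[0,1]$ and decreases in $\lambda$, so the limit $f(c)$ exists. A cycle is a configuration whose gain is its length. By Proposition~\ref{P:limit} we therefore have $C_n(c)\leq(f(c)+o(1))n$ with high probability.

\subsection{Sensitivity to the edge density}

An optimal configuration consists of paths and cycles whose average length is at least of order $\lambda$. To join them we will reserve a random set of edges of density $\epsilon$, and this requires $\epsilon\lambda$ to be large. But the obvious bound on the loss caused by reserving these edges is of order $\epsilon\lambda$. We need a better bound.

\begin{Prop}\label{P:sensitivity}
Fix $c>1$. As $\epsilon\to0$ and $\lambda\to\infty$,
$$V(c,\lambda)-V(c-\epsilon,\lambda)\leq o(\epsilon\lambda).$$
\end{Prop}

\begin{proof}
Let the rewards be uniform on $[1,1+\eta]$, where $0<\eta\leq1$. Mark each edge independently with probability $\epsilon/c$, and lower the rewards of the marked edges by $t$, where $0\leq t\leq2\lambda+2$. We first show that for every $\gamma>0$, the solutions of the corresponding equation satisfy
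\begin{equation}\label{small}
P(p>\gamma\lambda)\to0
\end{equation}
as $\epsilon\to0$ and $\lambda\to\infty$, uniformly in $t$, in $\eta$ and in the choice of solution.

Let $Y$ be a subsequential limit in law of $p/\lambda$. Then $|Y|\leq1$ and $Y\eqd\min(m_1,-m_2)$, where now $m_1\geq m_2$ are the two largest among a Poisson($c$) number of copies of $Y$ and the numbers $-1$ and $-\infty$. By Proposition~\ref{P:bethe}, $B$ is the optimal gain, so it lies in $[0,2]$. Dividing by $\lambda$ gives
\begin{equation}\label{balance}
E(m_1+m_2)^+-\frac c2\,E(Y+Y')^+=0.
\end{equation}

For $0<s<1$ put $G=cP(Y>s)$ and $N=cP(Y\geq-s)$. We have $\min(m_1,-m_2)>s$ precisely when one copy exceeds $s$ and no other copy is at least $-s$. We have $\min(m_1,-m_2)\geq-s$ precisely when some copy is at least $-s$ and at most one copy exceeds $s$. Thus
$$G=cGe^{-N},\qquad N=c\big((1+G)e^{-G}-e^{-N}\big).$$
If $G>0$, the first equation gives $N=\log c$. The second then reads $(1+G)e^{-G}=(1+N)e^{-N}$, so that $G=N=\log c$.

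Suppose that the essential supremum $K$ of $Y$ is positive. Applying this to every $s<K$, we find that $Y=K$ with probability $(\log c)/c$, and that otherwise $Y\leq-K$. The left hand side of \eqref{balance} is then
$$2K\Big(1-\frac{1+\log c}c\Big)-\frac{K\log^2c}c=\frac{2K}c\Big(c-1-\log c-\frac{\log^2c}2\Big).$$
This is positive, since $e^x>1+x+x^2/2$ for $x>0$. The contradiction shows that $Y\leq0$, which proves \eqref{small}.

Let $\psi(t)$ be the optimal gain. The configuration $X^\star$ for the parameter $t$ uses
$$u(t)=\frac\epsilon2\,P(\rho-t+p+p'>0)$$
marked edges per vertex, where $\rho$ is the reward before lowering. It is also a configuration for any other parameter $t'$, so $\psi(t')\geq\psi(t)-(t'-t)u(t)$. The function $\psi$ is Lipschitz, and hence $\psi'(t)=-u(t)$ almost everywhere.

We always have $u(t)\leq\epsilon/2$. For $t>2+2\gamma\lambda$ we have $u(t)\leq\epsilon P(p>\gamma\lambda)$. By \eqref{small}, and since $\gamma$ is arbitrary,
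$$\psi(0)-\psi(2\lambda+2)=o(\epsilon\lambda),$$
uniformly in $\eta$.

Now $\psi(0)\geq V(c,\lambda)$. When $t=2\lambda+2$, a marked edge can be replaced by two purchases without loss. The unmarked component of the root is a Poisson($c-\epsilon$) Galton-Watson tree, so $\psi(2\lambda+2)\leq V(c-\epsilon,\lambda)+\eta$. Let $\eta\to0$.
\end{proof}

\subsection{The length of the longest cycle}

We use the fact that a random digraph on $N$ vertices, with independent arcs of probability $d/N$, has with high probability a directed cycle through a fraction of the vertices that tends to 1 as $d\to\infty$; see \cite{KLS}.

\begin{proof}[Proof of Theorem \ref{T:cycle}]
Only the lower bound remains, and we may assume that $f=f(c)>0$. Fix a small $\eta>0$ and a large $A$, and put $\lambda=A/\epsilon$. By Proposition~\ref{P:sensitivity}, we can choose $\epsilon$ so small that $V(c-\epsilon,\lambda)>f-\eta$.

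The graph $G(n,c/n)$ contains the union of independent graphs $G(n,(c-\epsilon)/n)$ and $G(n,\epsilon/n)$. Take an optimal configuration in the first one. With high probability it covers at least $(f-\eta)n$ vertices. It has at most $n$ edges and nonnegative gain, so it buys at most $n/\lambda$ units. It therefore consists of at most $n/(2\lambda)$ paths, together with $o(n)$ cycles.

Cut these into oriented paths of exactly $k=\lfloor\eta\lambda\rfloor$ vertices. We lose fewer than $k$ vertices from each component, and obtain $N\geq(f-2\eta)n/k$ paths.

Draw an arc from a path $P$ to a path $Q$ if the second graph has an edge from one of the last $\lfloor\eta k\rfloor$ vertices of $P$ to one of the first $\lfloor\eta k\rfloor$ vertices of $Q$. These arcs are independent and equally likely. For small $\epsilon$ and large $n$, the mean outdegree is at least $\eta^3A(f-2\eta)/2$.

If $A$ is large enough, the digraph has with high probability a directed cycle through $(1-\eta)N$ of the paths. Following it, we use at least $(1-2\eta)k$ vertices of each of these paths. Hence
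$$C_n(c)\geq(1-\eta)(1-2\eta)(f-2\eta)\,n$$
with high probability. Since $\eta$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
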